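# On unimodular groups which are not measure equivalent to discrete groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G$ and $H$ be unimodular, locally compact, second countable groups. A *coupling* of $G$ and $H$ is a non-zero standard measure space $(\Omega,m)$ with a measure preserving action of $G\times H$, such that $\Omega\simeq G\times Y$ as a $G$-space and $\Omega\simeq H\times Z$ as an $H$-space, where $Y$ and $Z$ have finite measure. The groups are *measure equivalent* if a coupling exists. This notion is due to Gromov for countable groups and to Bader, Furman and Sauer [BFS] in general.

A group is measure equivalent to each of its lattices, and many groups without lattices are still measure equivalent to countable groups. For instance, every non-compact amenable unimodular group is measure equivalent to $\mathbb Z$ [KKR]. Thus the classical obstructions to lattices, irrational structure constants and $p$-adic unipotent groups, disappear for nilpotent groups. This raises the question whether *every* unimodular group is measure equivalent to a countable group. To our knowledge it has been open. The analogous question for quasi-isometry was answered negatively by Eskin, Fisher and Whyte [EFW], with groups that are not unimodular.

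We show that the answer is negative, both for connected and for totally disconnected groups.

**Theorem 1.**

(i) *There is a connected unimodular real algebraic group of dimension $64$ which is not measure equivalent to any totally disconnected group.*

(ii) *The compactly generated unimodular group $SL_5(\mathbb Q_2)\ltimes\mathbb Q_2^5$ is not measure equivalent to any real Lie group, connected or not.*

*In particular, neither group is measure equivalent to a countable group.*

The reason is that the classical obstructions return once a large simple group acts on the nilpotent group.

Throughout, $k$ is $\mathbb R$ or $\mathbb Q_p$. We fix $n\ge5$ such that $1$ is the only $n$-th root of unity in $k$, and put $S=SL_n(k)$. This group is simple. Let
$$T^{a,b}=(k^n)^{\otimes a}\otimes(k^{n*})^{\otimes b}.$$

**Definition.** An $S$-module is *small* if it is a finite direct sum of submodules of modules $T^{a,b}$ with $a\ne b$ and $a+b\le n-3$. A group $G=S\ltimes U$ is *admissible* if $U$ is the group of $k$-points of a non-trivial unipotent $k$-group, $S$ acts algebraically, and the Lie algebra $\mathfrak u$ is a small module.

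The adjoint representation identifies an admissible group $G$ with a closed normal subgroup of $\operatorname{Aut}(\mathfrak g)$ (Lemma 1). By a *compact extension* of $G$ we mean a closed subgroup $\hat G\subset\operatorname{Aut}(\mathfrak g)$ containing $G$ such that $\hat G/G$ is compact. Our main result describes the whole measure equivalence class of $G$.

**Theorem 2.** *Let $G$ be admissible and $H$ unimodular. The following are equivalent.*

(i) *$H$ is measure equivalent to $G$.*

(ii) *There is a continuous homomorphism with compact kernel from $H$ onto a closed subgroup of finite covolume in a compact extension of $G$.*

The consequences depend on the field.

**Theorem 3.** *An admissible group over $\mathbb Q_p$ is never measure equivalent to a real Lie group, and in particular never to a countable group.*

**Theorem 4.** *For an admissible group $G$ over $\mathbb R$ the following are equivalent.*

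(i) *$G$ is measure equivalent to a countable group.*

(ii) *$G$ is measure equivalent to a totally disconnected group.*

(iii) *Some compact extension of $G$ contains a lattice.*

*These conditions hold if $G$ can be defined over $\mathbb Q$. They fail if $\mathfrak u$ has no $\mathbb Q$-form.*

In Section 8 we construct a family $G_t$ of real groups which satisfy these conditions for rational $t$ and violate them for transcendental $t$.

For simple Lie groups of higher rank, the counterpart of Theorem 2 is due to Furman [F1]; see also [BFS]. His method turns superrigidity of self-couplings into a homomorphism, and we follow it in Section 5. The additional difficulty here is the unipotent radical of the target. Zimmer [Z2] and Fisher and Margulis [FM] remove such radicals for cocycles that are bounded or satisfy an integrability condition. The cocycles of a coupling are merely measurable. Our substitute is the vanishing theorem of Section 3, which needs no integrability. It is the source of the restriction to small modules, and we make no claim for other radicals.

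All topological groups are locally compact and second countable. Maps are measurable. An identity involving group elements and points is asserted for each choice of the group elements and almost all points; see [Z1, Appendix B] for the usual adjustments on null sets. The diagonal torus of $S$ is denoted by $D$, and $\mathfrak u_\chi$ is the weight space of a character $\chi$ of $D$.

## 2. Preparations

Let $G$ act on a probability space $Z$, preserving the measure. A *cocycle* is a map $\alpha:G\times Z\to H$ with $\alpha(gg',z)=\alpha(g,g'z)\alpha(g',z)$. It is *equivalent* to each cocycle $\varphi(gz)^{-1}\alpha(g,z)\varphi(z)$ with $\varphi:Z\to H$. We call it *compact* if it is equivalent to a cocycle with values in a compact subgroup.

If $\Omega\simeq H\times Z$ is a coupling, then $G$ preserves the measure of $Z$ and acts on $\Omega$ by
$$g(h,z)=(h\,\alpha(g,z)^{-1},gz)$$
for a cocycle $\alpha$. Passing to an equivalent cocycle amounts to a change of coordinates. The coupling is ergodic if and only if $Z$ is ergodic, and almost every ergodic component of a coupling is a coupling. We refer to [BFS, Appendix A] for these facts. Since $\Omega\simeq G\times Y$, we also have:

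$(*)$ *A closed subgroup of $G$ which fixes a non-zero integrable function on $\Omega$ is compact.*

We shall use the following results.

**Theorem A** (Zimmer [Z1, 5.2.5 and 10.1.6]). *Let $S$ act ergodically on a probability space $Z$. Let $\mathbf L$ be a connected adjoint $k$-simple group and $\beta:S\times Z\to\mathbf L(k)$ a cocycle with algebraic hull $\mathbf L$. Then $\beta$ is compact, or equivalent to a $k$-rational epimorphism $SL_n\to\mathbf L$.*

**Theorem B** (Schmidt, Zimmer [Z1, 9.1.1]). *Let a group with property (T) act ergodically on a probability space. Then every cocycle with values in an amenable group is compact.*

This applies to $SL_r(k)$ for $r\ge3$.

**Theorem C** (Howe–Moore [HM]). *If $S$ acts ergodically on a probability space, then so does each closed non-compact subgroup of $S$.*

**Theorem D** (Fisher–Morris–Whyte [FMW]). *Suppose that a cocycle is equivalent to a continuous homomorphism on almost every ergodic component. Then it is equivalent to a measurable cocycle $(g,z)\mapsto\theta_z(g)$, where the continuous homomorphism $\theta_z$ depends only on the ergodic component of $z$.*

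Recall also that an epimorphism of $k$-groups maps the $k$-points onto an open subgroup of finite index [BS].

**Lemma 1.** (a) *Let $\chi$ be a weight of a small module and $r$ a root of $S$. Then $D$ has a cocharacter $\tau$ with $r\circ\tau=1$ and $\chi\circ\tau\ne1$. In particular $\chi$ is non-trivial.*

(b) *An admissible group $G$ is generated by $S$ and the sets $\exp\mathfrak u_\chi$. It is unimodular and compactly generated, and it has no non-trivial compact normal subgroup. The centre of $\mathfrak g$ is zero, and $\operatorname{Ad}$ identifies $G$ with a closed normal subgroup of $\operatorname{Aut}(\mathfrak g)$.*

*Proof.* (a) Write $\chi(d)=\prod d_i^{m_i}$, where $\sum m_i=a-b\ne0$ and at least three of the $m_i$ vanish. Let $r(d)=d_i/d_j$. If the assertion fails, then
$$(m_1,\dots,m_n)=c(e_i-e_j)+c'(1,\dots,1)$$
for some rational $c,c'$. A vanishing coordinate outside $\{i,j\}$ gives $c'=0$. Hence $\sum m_i=0$, a contradiction.

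(b) The sets $\exp\mathfrak u_\chi$ generate the nilpotent group $U$, since they generate its abelianization. By (a), each of them is contracted to the identity by an element of $D$. As $S$ is simple and compactly generated, it follows that $G$ is unimodular and compactly generated.

A compact normal subgroup projects trivially to $S$, and so does the centre. Both are then trivial, because every non-trivial element of $U$ has an unbounded $D$-orbit. In the same way $\mathfrak g$ has no centre.

Thus $\operatorname{Ad}$ is injective on $G$. Its image is open, hence closed, in the $k$-points of the algebraic group of inner automorphisms. The image is exactly the subgroup generated by the unipotent $k$-points of that group, since these lift to $G$ and $G$ is generated by unipotent elements. It is therefore normal in $\operatorname{Aut}(\mathfrak g)$. ∎

An element is called *hyperbolic* if it equals $\tau(t)$ for a non-trivial $k$-cocharacter $\tau$ and some $t\in k^*$ with $|t|\ne1$.

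**Lemma 2.** *Let $T$ be a measure preserving automorphism of a finite measure space $W$. Let a hyperbolic element $d$ act in an algebraic representation $V$. If $\psi:W\to V$ satisfies $\psi(Tw)=d\,\psi(w)$, then $d\,\psi(w)=\psi(w)$.*

*Proof.* The operator $d$ is diagonalizable and its eigenvalues are powers of $t$. Let $f$ be a coordinate of $\psi$ with eigenvalue $\lambda\ne1$. Then $|\lambda|\ne1$, and the distribution of $|f|$ is a finite measure invariant under multiplication by $|\lambda|$. It is therefore concentrated at $0$. ∎

The next lemma is a standard consequence of Theorems A and B.

**Lemma 3.** *Let $S$ act ergodically on a probability space $Z$, and let $\beta:S\times Z\to S$ be a cocycle. Then $\beta$ is equivalent to an algebraic automorphism of $S$, or it becomes compact over a finite ergodic extension of $Z$.*

*Proof.* We begin with a remark. Let $q:H\to H'$ be a continuous homomorphism with open image of finite index. Let $\gamma$ be an $H$-valued cocycle over an ergodic action such that $q\circ\gamma$ is compact. Then there is an equivariant map from the base to $H'/C$ with $C$ compact, and by ergodicity it takes values in one $H$-orbit. So $\gamma$ is equivalent to a cocycle with values in the preimage of a compact subgroup.

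Now regard $S$ as a normal subgroup of finite index in $PGL_n(k)$. Let $\mathbf L\subset PGL_n$ be the algebraic hull of $\beta$.

Suppose $\mathbf L\ne PGL_n$. After passing to a finite ergodic extension, $\mathbf L$ is connected [Z1, 9.2.6]. For reasons of dimension, no adjoint $k$-simple quotient of $\mathbf L$ is a quotient of $SL_n$. By Theorem A, the image of $\beta$ in each of them is compact. By the remark, $\beta$ is equivalent to a cocycle with values in a solvable-by-compact group. By Theorem B it is compact in $PGL_n(k)$, and by the remark it is compact in $S$.

Suppose $\mathbf L=PGL_n$ and $\beta$ is not compact. By Theorem A,
$$\beta(s,z)=\varphi(sz)\pi(s)\varphi(z)^{-1},$$
where $\varphi:Z\to PGL_n(k)$ and the epimorphism $\pi$ lifts to a $k$-automorphism of $SL_n$. The class of $\varphi$ modulo $S$ is invariant, hence constant. After conjugating $\pi$ by a representative of this class, we may take $\varphi$ with values in $S$. ∎

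## 3. A vanishing theorem

**Proposition 1.** *Let $S$ act ergodically on a probability space $Z$, and let $V$ be a small module. Suppose that a measurable map $b:S\times Z\to V$ satisfies*
$$b(ss',z)=b(s,s'z)+s\,b(s',z).$$
*Then $b(s,z)=f(sz)-s f(z)$ for some measurable $f:Z\to V$.*

*Proof.* The assertion passes to direct sums and direct summands. We may therefore assume that $V$ is one of the tensor spaces in the definition.

*Step 1: one coordinate.* Let $\xi$ be a coordinate function for the monomial basis of $V$, and let $\chi$ be the weight of the corresponding monomial. At least three indices do not occur in this monomial. Let $L\simeq SL_3(k)$ be the subgroup of $S$ acting on three such indices. It fixes $\xi$ and is normalized by $D$. Hence $\chi$ extends to a character of $LD$ which is trivial on $L$, and $c=\xi\circ b$ satisfies
$$c(ss',z)=c(s,s'z)+\chi(s)c(s',z)\qquad(s,s'\in LD).$$
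Evaluating $c$ on $dl=(dld^{-1})d$ gives
$$c(dld^{-1},dz)=\chi(d)c(l,z)+c(d,lz)-c(d,z)\qquad(l\in L,\ d\in D).\tag{1}$$

On $L$ the map $c$ is an ordinary cocycle with values in the additive group $k$. The group $L$ is ergodic by Theorem C and has property (T). By Theorem B there are a compact subgroup $C\subset k$ and a function $h$ with
$$c(l,z)\equiv h(lz)-h(z)\pmod C\qquad(l\in L).\tag{2}$$

We claim that $C=0$ can be achieved. For $k=\mathbb R$ this is automatic. For $k=\mathbb Q_p$, choose $d\in D$ with $|\chi(d)|<1$ and define $h'$ by
$$h'(dz)=\chi(d)h(z)+c(d,z).$$
By (1), relation (2) holds with $h'$ and $\chi(d)C$ in place of $h$ and $C$. Iterating, we find functions $h_j$ which satisfy (2) modulo $C_j=\chi(d)^jC$.

The difference $h_{j+1}-h_j$ is $L$-invariant modulo $C_j$, hence constant modulo $C_j$. Subtracting constants successively, we may assume that it takes values in $C_j$. Then the $h_j$ converge uniformly, and their limit satisfies (2) with $C=0$. This proves the claim.

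Subtract $h(sz)-\chi(s)h(z)$ from $c(s,z)$. Now $c$ vanishes on $L$. By (1), each function $c(d,\cdot)$ is $L$-invariant, hence equal to a constant $c(d)$. Since $D$ is commutative,
$$(1-\chi(d'))\,c(d)=(1-\chi(d))\,c(d').$$
As $\chi$ is non-trivial, $c(d)=(1-\chi(d))c_0$ for some $c_0\in k$. Returning to the original $b$ and putting $f_\xi=h+c_0$, we obtain
$$\xi(b(d,z))=f_\xi(dz)-\chi(d)f_\xi(z)\qquad(d\in D).$$

*Step 2: all coordinates.* The subgroup $L$ depends on $\xi$, but $D$ does not. Let $f:Z\to V$ have the coordinates $f_\xi$. After subtracting $f(sz)-sf(z)$ from $b(s,z)$, we may assume that $b$ vanishes on $D$.

Let $u$ lie in the root subgroup of a root $r$, and let $d\in D$ satisfy $r(d)=1$. From $ud=du$ we get
$$b(u,dz)=d\,b(u,z).$$
By Lemma 1(a), for each weight $\chi$ of $V$ there is a hyperbolic $d$ of this kind with $\chi(d)\ne1$. By Lemma 2, the $\chi$-component of $b(u,\cdot)$ vanishes. Thus $b$ vanishes on all root subgroups, and these generate $S$. ∎

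## 4. The cocycle of a coupling

**Proposition 2.** *Let $G=S\ltimes U$ and $G'=S\ltimes U'$ be admissible, and let $\Omega\simeq G'\times Z$ be an ergodic coupling of $G$ and $G'$. Then its cocycle $\alpha:G\times Z\to G'$ is equivalent to a continuous injective homomorphism.*

*Proof.* Each set $\exp\mathfrak u_\chi$ is contracted by an element of $S$. By Mautner's lemma and Lemma 1, every $S$-invariant vector in $L^2(Z)$ is $G$-invariant. So $S$ is ergodic on $Z$.

*Step 1.* Let $\beta:S\times Z\to S$ be the restriction of $\alpha$ to $S$, followed by the projection $G'\to S$.

Suppose that $\beta$ becomes compact over a finite ergodic extension $Z'$ of the $S$-space $Z$. Over $Z'$, the cocycle $\alpha|_S$ is then equivalent to one with values in $CU'$, where $C\subset S$ is compact. This group is amenable, so $\alpha|_S$ is compact over $Z'$ by Theorem B. Consequently $G'\times Z'$ contains an $S$-invariant set of finite positive measure. Summing its characteristic function over the fibres of $G'\times Z'\to\Omega$ gives a contradiction to $(*)$.

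By Lemma 3 we may therefore assume that
$$\alpha(s,z)=\nu(s,z)\pi(s)\qquad(s\in S),$$
where $\pi$ is an algebraic automorphism of $S$ and $\nu$ takes values in $U'$.

*Step 2.* Let $U'=U_1\supset U_2\supset\cdots$ be the descending central series, and suppose that $\nu$ takes values in $U_j$. Let $S$ act on $V=U_j/U_{j+1}$ through $\pi$. This module is small, because twisting by $\pi$ turns $T^{a,b}$ into $T^{a,b}$ or $T^{b,a}$.

The image $b$ of $\nu$ in $V$ satisfies the hypothesis of Proposition 1. Lift the resulting function $f$ to a map $\varphi:Z\to U_j$, and replace $\alpha$ by $\varphi(gz)^{-1}\alpha(g,z)\varphi(z)$. The new $\nu$ takes values in $U_{j+1}$. After finitely many steps we have
$$\alpha(s,z)=\pi(s)\qquad(s\in S).$$

*Step 3.* Let $u\in\exp\mathfrak u_\chi$. Since $D$ has rank at least two, it contains a hyperbolic element $d$ with $\chi(d)=1$. Then $d$ commutes with $u$, so
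$$\alpha(u,dz)=\pi(d)\,\alpha(u,z)\,\pi(d)^{-1}.$$
Realize $G'$ as a matrix group and apply Lemma 2 to conjugation by $\pi(d)$. It follows that $\alpha(u,\cdot)$ is $d$-invariant. By Theorem C it is constant.

The elements $g$ for which $\alpha(g,\cdot)$ is constant form a subgroup. By Lemma 1 this subgroup is $G$. Hence $\alpha(g,z)=\theta(g)$ for a homomorphism $\theta$, which is measurable and therefore continuous.

Finally, $\ker\theta$ preserves every set $B\times Z$ with $B\subset G'$ compact. It is compact by $(*)$, and trivial by Lemma 1. ∎

From now on we regard $G$ as a subgroup of $\operatorname{Aut}(\mathfrak g)$.

**Corollary.** *Let $\Sigma$ be a coupling of an admissible group $G$ with itself. Then there is a map $F:\Sigma\to\operatorname{Aut}(\mathfrak g)$ with*
$$F((g_1,g_2)\sigma)=g_1F(\sigma)g_2^{-1}.$$

*Proof.* By Proposition 2 and Theorem D, there are coordinates $\Sigma\simeq G\times Z$ in which
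$$(g_1,g_2)(h,z)=(g_1h\,\theta_z(g_2)^{-1},g_2z).$$
Here the $\theta_z:G\to G$ are continuous injective homomorphisms, and $\theta_{gz}=\theta_z$. Continuous homomorphisms of Lie groups over $\mathbb R$ or $\mathbb Q_p$ are analytic. The differential $d\theta_z$ is injective, so it lies in $\operatorname{Aut}(\mathfrak g)$, and it depends measurably on $z$. Since
$$\operatorname{Ad}(\theta_z(g))\circ d\theta_z=d\theta_z\circ\operatorname{Ad}(g),$$
the map $F(h,z)=\operatorname{Ad}(h)\circ d\theta_z$ has the required property. ∎

## 5. From couplings to homomorphisms

We now apply the method of [F1] and [BFS]. The following lemma is the "strong ICC" condition of the latter paper.

**Lemma 4.** *Let an admissible group $G$ act on a finite measure space $W$, preserving the measure. If $\psi:W\to\operatorname{Aut}(\mathfrak g)$ satisfies $\psi(gw)=g\psi(w)g^{-1}$, then $\psi=1$.*

*Proof.* The differentials of the $k$-cocharacters of $G$ span an ideal of $\mathfrak g$. It contains $\mathfrak{sl}_n$, hence also $[\mathfrak{sl}_n,\mathfrak u]=\mathfrak u$. So there are finitely many cocharacters whose differentials $X_i$ span $\mathfrak g$.

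By Lemma 2, almost every $\psi(w)$ commutes with a hyperbolic element of each of these cocharacters. It thus preserves their weight spaces and commutes with every $\operatorname{ad}X_i$. Hence $\operatorname{ad}(\psi(w)X)=\operatorname{ad}X$ for all $X\in\mathfrak g$. Since $\mathfrak g$ has no centre, $\psi(w)=1$. ∎

*Proof of Theorem 2.* A compact extension $\hat G$ is unimodular. With its Haar measure it is a coupling of $G$ and any closed unimodular subgroup of finite covolume. Compact kernels do not affect measure equivalence. So (ii) implies (i).

Conversely, let $(\Omega,m)\simeq G\times Y\simeq H\times Z$ be a coupling. We may take it to be ergodic.

*Step 1: the homomorphism.* The quotient of $\Omega\times\Omega$ by the diagonal action of $H$ is a coupling of $G$ with itself. The preceding corollary gives an $H$-invariant map $F:\Omega\times\Omega\to\operatorname{Aut}(\mathfrak g)$ with
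$$F(g_1\omega_1,g_2\omega_2)=g_1F(\omega_1,\omega_2)g_2^{-1}.$$
Consider
$$\psi(\omega_1,\omega_2,\omega_3)=F(\omega_1,\omega_2)\,F(\omega_2,\omega_3)\,F(\omega_1,\omega_3)^{-1}.$$
This map is invariant under $H$ and under the second and third copies of $G$. It therefore descends to
$$W=\Omega^3/(H\times G\times G)\simeq Z\times Y\times Y.$$
The first copy of $G$ preserves the finite measure of $W$ and acts on the values of $\psi$ by conjugation. By Lemma 4, $\psi=1$.

Fix a typical $\omega_0$ and put $\Phi(\omega)=F(\omega,\omega_0)$. Then $\Phi$ is $G$-equivariant and $F(\omega_1,\omega_2)=\Phi(\omega_1)\Phi(\omega_2)^{-1}$. The $H$-invariance of $F$ shows that $\Phi(\omega)^{-1}\Phi(h\omega)$ is essentially independent of $\omega$. Denote its value by $\rho(h)^{-1}$. Then $\rho:H\to\operatorname{Aut}(\mathfrak g)$ is a measurable, hence continuous, homomorphism, and
$$\Phi(gh\omega)=g\,\Phi(\omega)\,\rho(h)^{-1}.\tag{3}$$

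*Step 2: the compact extension.* By (3), $\Phi$ induces a map from $Y$ to $Q=\operatorname{Aut}(\mathfrak g)/G$. The image of the measure of $Y$ is a finite measure on $Q$, invariant under right translation by $\rho(H)$. The stabilizer of a non-zero finite measure is compact. So the closure $K$ of the image of $\rho(H)$ in $Q$ is compact.

Let $\hat G$ be the preimage of $K$. By ergodicity $\Phi$ takes values in a single coset $a\hat G$. Replacing $\Phi,\rho,\hat G$ by $\Phi a^{-1}$, $a\rho a^{-1}$, $a\hat Ga^{-1}$, we may assume that $\Phi$ takes values in $\hat G$.

The finite measure on $K$ is invariant under a dense subgroup, so it is a Haar measure. Along the cosets of $G$, the measure $\Phi_*m$ is given by the Haar measure of $G$. Hence $\Phi_*m$ is a Haar measure on $\hat G$, which we denote by $|\cdot|$.

*Step 3: properness and covolume.* Let $B\subset H$ have finite positive measure. The image under $\Phi$ of the restriction of $m$ to $B\times Z$ has an integrable density $f\ge0$ on $\hat G$. After multiplying $f$ by a constant, (3) gives
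$$\int_H f(x\rho(h))\,dh=1\quad\text{for almost all }x\in\hat G.\tag{4}$$
Choose $\varepsilon>0$ such that $E=\{f\ge\varepsilon\}$ has positive measure. Integrating (4) over $E$ yields
$$\int_H|E\cap E\rho(h)^{-1}|\,dh\le|E|/\varepsilon<\infty.$$
For $x$ in some neighbourhood $O$ of the identity we have $|E\cap Ex^{-1}|\ge|E|/2$. Thus $\rho^{-1}(O)$ has finite measure.

Take a compact neighbourhood $O_1$ of the identity with $O_1O_1\subset O$. Then $\rho^{-1}(O_1)$ is compact, for otherwise $\rho^{-1}(O)$ would contain infinitely many disjoint translates of an open set. Hence $\rho$ is proper: its kernel is compact and its image is closed.

The groups $\hat G$ and $\rho(H)$ are unimodular. By (4) and Weil's integration formula, the invariant volume of $\hat G/\rho(H)$ is a constant multiple of $\int f$, and so is finite. ∎

## 6. $p$-adic groups

*Proof of Theorem 3.* Suppose that a real Lie group $H$ is measure equivalent to $G$, and let $\rho:H\to\hat G$ be given by Theorem 2. Since $\hat G$ is totally disconnected, $\rho$ is trivial on the identity component of $H$. Thus $\Gamma=\rho(H)$ is a lattice in $\hat G$.

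Let $C$ be a compact open subgroup of $\hat G$. The group $U$ is normal in $\hat G$, so $CU$ is an open subgroup and $\Gamma\cap CU$ is a lattice in it.

Every compact subset of the $p$-adic unipotent group $U$ generates a relatively compact subgroup. Applying this to $C$-invariant compact sets, we see that $CU$ is an increasing union of compact subgroups. Hence $\Gamma\cap CU$ is an increasing union of finite groups.

A finite subgroup of $GL_N(\mathbb Q_p)$ embeds into $GL_N(\mathbb Z/p^2\mathbb Z)$, so the orders of these groups are bounded. Thus $\Gamma\cap CU$ is finite and $CU$ is compact. This is impossible, because $U$ is closed and non-compact. ∎

The case $n=5$, $p=2$, $U=\mathbb Q_2^5$ is Theorem 1(ii).

**Corollary.** *There is a connected, locally finite, vertex-transitive graph whose automorphism group is unimodular and not measure equivalent to any countable group.*

*Proof.* Let $G$ be admissible over $\mathbb Q_p$, and let $A$ be the automorphism group of a Cayley–Abels graph of $G$. By Lemma 1, $G$ embeds as a closed cocompact subgroup of $A$. Since $G$ is unimodular, $A/G$ carries a measure which $A$ rescales by its modular character. This measure is finite, so the character is trivial. Thus $A$ is unimodular and measure equivalent to $G$. ∎

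## 7. Real groups

**Theorem E** (Mostow [Mo]; see Geng [G] for this formulation). *Let $L$ be a connected Lie group. Assume that no non-trivial compact factor of a Levi subgroup acts trivially on the radical. Then every lattice of $L$ meets the nilradical in a lattice.*

*Proof of Theorem 4.* Clearly (i) implies (ii). Assume (ii). By Theorem 2, some compact extension of $G$ has a closed totally disconnected subgroup of finite covolume. Such a subgroup of a real Lie group is discrete, which gives (iii). Theorem 2 also shows that (iii) implies (i).

If $G$ is defined over $\mathbb Q$, then $G(\mathbb Z)$ is a lattice by the theorem of Borel and Harish-Chandra, because $G$ has no non-trivial characters.

It remains to show that (iii) gives a $\mathbb Q$-form of $\mathfrak u$. Let $\hat G$ contain a lattice. Its identity component $L$ has finite index and therefore contains a lattice too.

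We claim that an automorphism $h$ of $\mathfrak g$ which is trivial on $\mathfrak u$ is unipotent. Indeed, $hX-X$ centralizes $\mathfrak u$ for every $X\in\mathfrak g$. The simple algebra $\mathfrak g/\mathfrak u$ acts faithfully on $\mathfrak u/[\mathfrak u,\mathfrak u]$, so $hX-X\in\mathfrak u$. Hence $(h-1)^2=0$. Consequently no non-trivial compact subgroup of $L$ centralizes $U$, and Theorem E applies to $L$.

Let $N\supset U$ be the nilradical of $L$. The group $L/U$ is the direct product of $S$ and a compact group, so $N/U$ is compact. Thus $N=UT$, where $T$ is the maximal compact subgroup of $N$. In a connected nilpotent Lie group this subgroup is central. By the claim it is trivial, and $N=U$.

Hence $U$ contains a lattice. By Malcev's criterion [R, Theorem 2.12], $\mathfrak u$ has a $\mathbb Q$-form. ∎

## 8. A family of examples

Let $k=\mathbb R$, $n=5$ and $E=\mathbb R^5$. For a real number $t\ne0,1$ put
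$$v_1=(1,0),\qquad v_2=(0,1),\qquad v_3=(1,1),\qquad v_4=(1,t).$$
Let $\mathfrak u_t=E^4\oplus(\Lambda^2E\otimes\mathbb R^2)$, where the second summand is central and
$$[(x_1,\dots,x_4),(y_1,\dots,y_4)]=\sum_{i=1}^4(x_i\wedge y_i)\otimes v_i .$$
The group $S=SL_5(\mathbb R)$ acts on $\mathfrak u_t$ by automorphisms, and the modules $E$ and $\Lambda^2E$ are small. Hence $G_t=S\ltimes\exp\mathfrak u_t$ is a connected admissible group of dimension $24+20+20=64$.

**Proposition 3.** *The group $G_t$ is measure equivalent to a countable group if $t$ is rational. It is not measure equivalent to any totally disconnected group if $t$ is transcendental. Each measure equivalence class contains $G_t$ for at most six values of $t$.*

*Proof.* The first assertion follows from Theorem 4.

For the others we recover $t$ from the complexified Lie algebra. A complex linear form $\zeta$ on $[\mathfrak u_t,\mathfrak u_t]$ is the same as a linear map $\zeta:\mathbb C^2\to\Lambda^2E_{\mathbb C}^*$. The alternating form $\zeta([\cdot,\cdot])$ on the abelianization $E_{\mathbb C}^4$ is the direct sum of the four forms $\zeta(v_i)$.

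If $\zeta\ne0$, at most one of these four forms vanishes. So the rank is at most $6$ exactly when $\zeta(v_i)=0$ for some $i$ and the image of $\zeta$ consists of decomposable forms. This locus has four irreducible components. Their linear spans are
$$W_i=\{\zeta:\zeta(v_i)=0\},\qquad i=1,\dots,4.$$
Thus the set $\{W_1,\dots,W_4\}$ is determined by the Lie algebra.

The spaces $W_3$ and $W_4$ are graphs of isomorphisms $A_3,A_4:W_1\to W_2$, and $A_4=tA_3$. Renumbering the $W_i$ replaces $t$ by one of the six associated cross-ratios. Hence the set of these cross-ratios is an invariant of $\mathfrak u_t$.

If $\mathfrak u_t$ has a $\mathbb Q$-form, every field automorphism of $\mathbb C$ permutes the $W_i$. Then $t$ has finitely many conjugates and is algebraic. Together with Theorem 4, this proves the second assertion.

Finally, suppose that $G_t$ and $G_{t'}$ are measure equivalent. Proposition 2 gives an injective homomorphism $\mathfrak g_t\to\mathfrak g_{t'}$, which is bijective since the dimensions agree. So $\mathfrak u_t\simeq\mathfrak u_{t'}$, and $t'$ is one of the six cross-ratios associated with $t$. ∎

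This proves Theorem 1(i). It also shows that continuum many measure equivalence classes of connected unimodular Lie groups contain no countable group.

**Remark.** Feldman and Moore asked whether every ergodic equivalence relation of type $\mathrm{II}_1$ is generated by an essentially free action of a countable group. The first counterexamples are due to Furman [F2]. By [KKR], two unimodular groups are measure equivalent if they have free ergodic probability preserving actions with stably isomorphic cross-section relations. Hence, for the groups of Theorem 1, the cross-section relation of *every* such action is a counterexample, and so is each of its restrictions to a set of positive measure.
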